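# The n-point function as an integral over a permutohedron, and its uniform large genus asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Xu proved a recursion for the $n$-point function of $\psi$-class intersection numbers. We solve it: in every genus, the $n$-point function is given by the integral of a power of one quadratic polynomial over a permutohedron. We prove a more general formula covering all linear Hodge integrals, hence all connected single Hurwitz numbers. From it we derive asymptotic equivalents as $g\to\infty$ for the $n$-point function and for Hurwitz numbers. They hold uniformly, with no restriction on the number of points, the arguments, or the ramification profile.

## 1. Introduction

For $x=(x_1,\dots,x_n)$ and $I\subset[n]=\{1,\dots,n\}$, write $x_I=\sum_{i\in I}x_i$, $X=x_{[n]}$ and $x|_I=(x_i)_{i\in I}$. Put
$$F_g(x)=\int_{\overline{\mathcal M}_{g,n}}\frac1{\prod_i(1-x_i\psi_i)},\qquad 
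\mathcal F_g(x)=\int_{\overline{\mathcal M}_{g,n}}\frac{1-\lambda_1+\dots+(-1)^g\lambda_g}{\prod_i(1-x_i\psi_i)} .$$
As usual, $F_0=\mathcal F_0=X^{n-3}$ also for $n=1,2$. Thus $F_g$ is the homogeneous part of $\mathcal F_g$ of top degree $3g-3+n$. The main theorem of Liu and Xu, in the form [LX, Proposition 2.1(ii)], states that for $n\ge2$
$$(2g+n-1)XF_g=\frac{X^4}{12}F_{g-1}+\frac12\sum_{\substack{I\sqcup J=[n],\ I,J\neq\emptyset\\ g_1+g_2=g}}x_I^2x_J^2\,F_{g_1}(x|_I)F_{g_2}(x|_J).\tag{1}$$

Let $\mu=(\mu_1,\dots,\mu_n)$ be positive integers with sum $d$, and put $r=2g-2+n+d$. Let $h_{g,\mu}$ be the number of ways to write a fixed permutation of cycle type $\mu$ as a product of $r$ transpositions generating a transitive group. The ELSV formula [ELSV] is
$$\frac{h_{g,\mu}}{r!}=\prod_i\frac{\mu_i^{\mu_i}}{(\mu_i-1)!}\cdot\mathcal F_g(\mu).\tag{2}$$

### Previous results

*Exact formulas.* Liu and Xu iterate (1) to a sum over weighted binary trees. Okounkov [Ok] writes $\sum_gF_g$ as an alternating sum of error-function integrals over cyclically ordered set partitions. Buryak [Bu] writes it as a Gaussian integral of an oscillating sum over permutations. Alexandrov, Hernández Iglesias and Shadrin [AHS] symmetrized Buryak's formula and identified it with Okounkov's. Bertola, Dubrovin and Yang [BDY] give a permutation sum for a Laplace-dual series. For Hodge integrals and Hurwitz numbers there are the operator formula of Okounkov and Pandharipande [OP] and the graph sums of [BDKS].

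*Asymptotics of intersection numbers.* Aggarwal [Ag] found the asymptotics of the coefficients of $F_g$ for $n=o(\sqrt g)$. Guo, Yang and Zagier [GYZ] removed the restriction on $n$ for monomials containing every variable. For general monomials their estimate has an additive error, which can exceed the main term when many exponents vanish. It therefore does not give an equivalent for $F_g(x)$ when $n$ is of order $g$ or larger.

*Asymptotics of Hurwitz numbers.* As $g\to\infty$, equivalents were known for fixed $\mu$ [DYZ, DHR]. Louf and Teyssier [LT] recently reached the range $2g/d-\log d\to\infty$, also for double Hurwitz numbers. Chapuy, Louf and Walsh [CLW] estimated the *disconnected* numbers for $\mu=(1^d)$ with $r$ proportional to $d$. They asked for an estimate of the connected numbers, even up to a factor $e^{o(d)}$. For uniform results on other models, see [EFLW, BL, W].

### New results

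On a hyperplane $\sum y_i=\text{const}$ we use the measure $dy=dy_1\cdots dy_{n-1}$, a unit mass if $n=1$. For $x\in\mathbb R_{>0}^n$ and $s>0$ define two permutohedra:
$$Z(x)=\Big\{y\in\mathbb R^n:\ y_{[n]}=0,\quad y_I\ge-\tfrac12x_I(X-x_I)\ \text{ for all }I\Big\},$$
$$\Pi_s(x)=\Big\{p\in\mathbb R^n:\ p_{[n]}=1,\quad p_I\ge\frac{e^{sx_I/X}-1}{e^s-1}\ \text{ for all }I\Big\}.$$

**Theorem A.** *Let $n\ge1$ and $x\in\mathbb R_{>0}^n$. For all $g\ge0$,*
$$F_g(x)=\frac1{g!\,X\,x_1\cdots x_n}\int_{Z(x)}\Big(\frac{X^3}{24}-\sum_i\frac{y_i^2}{2x_i}\Big)^g\,dy.\tag{3}$$
*More generally, for all small $s>0$, and for all $s>0$ if the $x_i$ are integers,*
$$\sum_{g\ge0}\mathcal F_g(x)\Big(\frac sX\Big)^{2g-2+n+X}=\frac{(2\sinh\frac s2)^{X-1}}{X\prod_i x_i^{x_i}}\int_{\Pi_s(x)}\prod_ip_i^{x_i-1}\,dp.\tag{4}$$

The recursion (1) is the divergence theorem applied to (3); see Corollary 3.1. Both integrands are positive and both domains are convex. This is what leads to the next two theorems.

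By homogeneity we may assume $X=1$ when studying $F_g$. Put
$$J(y)=\int_{-1/2}^{1/2}e^{-yt^2/2}dt,\qquad K(\tau)=\frac\tau{24}+\sum_i\log J(\tau x_i),\qquad \varepsilon_0(\tau)=1-\sum_i\frac{x_ie^{-\tau x_i/8}}{J(\tau x_i)}.$$

**Theorem B.** *Let $\tau>0$ be the unique solution of $\tau K'(\tau)=g-\frac12$. As $g\to\infty$,*
$$F_g(x)=(1+o(1))\,\frac{e^{K(\tau)}}{2\pi\,\tau^{g-1/2}}\sqrt{\frac{\varepsilon_0(\tau)}{(\tau\partial_\tau)^2K(\tau)}},$$
*uniformly over all $n\ge1$ and all $x\in\mathbb R^n_{>0}$ with $X=1$.*

For the Hodge version, put $D=s\,\partial_s$, $a=s/(e^s-1)$, $b=a+s$, and
$$P_x(s)=\frac1{\Gamma(x)}\int_{ax}^{bx}t^{x-1}e^{-t}dt,\qquad \rho_x=D\log P_x,$$
$$L(s)=(d-1)\log\big(2\sinh\tfrac s2\big)+\sum_i\log P_{\mu_i}(s),\qquad \varepsilon(s)=\sum_i\frac{\mu_i}d(1-\rho_{\mu_i}).$$

**Theorem C.** *For $d\ge2$ and $g\ge1$, the equation $DL(s)=r$ has a solution $s>0$. As $g\to\infty$,*
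$$\frac{h_{g,\mu}}{r!}=(1+o(1))\,\frac2{d!}\Big(\frac ds\Big)^re^{L(s)}\sqrt{\frac{\varepsilon(s)}{2\pi D^2L(s)}},$$
*uniformly over all partitions $\mu$ of all integers $d\ge2$, and all such solutions $s$.*

For $\mu=(1^d)$ the functions are elementary:
$$L(s)=(2d-1)\log\big(2\sinh\tfrac s2\big)-\tfrac{ds}2\coth\tfrac s2,\qquad \varepsilon(s)=1-\Big(\frac{s/2}{\sinh (s/2)}\Big)^2 .$$
This answers the question of [CLW], with a full equivalent. The formulas are already close for $g=2$. We have $h_{2,(1^4)}=4959360$, and Theorem C gives about $5.1\cdot10^6$. We have $F_2(\frac12,\frac12)\approx5.3\cdot10^{-4}$, and Theorem B gives about $5.6\cdot10^{-4}$. We do not prove a rate of convergence.

The only geometric input is (2). The polytope $Z(x)$ was suggested by the formulas of Okounkov and Buryak: the permutation sum in [AHS, Section 3] can be read as Brion's vertex expansion for $Z(x)$. Other borrowed ideas are credited where they occur.

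## 2. Hurwitz numbers and polytopes

A *chain* is a sequence $\emptyset=S_0\subsetneq S_1\subsetneq\dots\subsetneq S_\ell=[n]$. The first lemma is a form of the Brianchon–Gram relation.

**Lemma 2.1.** *Let $\varphi$ be a submodular function on the subsets of $[n]$ with $\varphi(\emptyset)=\varphi([n])=0$. Then*
$$\sum_{\text{chains}}(-1)^{\ell-1}\prod_{0<\alpha<\ell}\mathbf 1[\varphi(S_\alpha)<0]=\mathbf 1[\varphi\ge0].$$

*Proof.* The sum is $1$ minus the Euler characteristic of the order complex of $\{S:\varphi(S)<0\}$. Suppose this poset is nonempty, and let $M$ minimize $\varphi$. Then
$$\varphi(S\cup M)\le\varphi(S)+\varphi(M)-\varphi(S\cap M)\le\varphi(S).$$
So $S\mapsto S\cup M$ maps the poset to itself, and the relations $S\subset S\cup M\supset M$ contract the complex. ∎

Put $H_\mu(u)=\sum_gh_{g,\mu}u^r/r!$ and $q=e^u$. For $0=d_0<d_1<\dots<d_\ell=d$, let
$$A(d_1,\dots,d_\ell)=\sum_\nu\binom{d-1}{\nu_1,\dots,\nu_\ell}\prod_{\alpha=1}^\ell(q^{d_\alpha}-q^{d_{\alpha-1}})^{\nu_\alpha}.$$
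The sum is over $\nu\in\mathbb Z_{\ge0}^\ell$ with total $d-1$ and with $\nu_1+\dots+\nu_\alpha\ge d_\alpha$ for all $\alpha<\ell$.

**Lemma 2.2.** $\displaystyle d!\,q^{\binom d2}H_\mu(u)=\sum_{\text{chains}}(-1)^{\ell-1}A(\mu_{S_1},\dots,\mu_{S_\ell}).$

*Proof.* Write $\mathsf s_\lambda,\mathsf h_k,\mathsf p_\mu$ for the Schur, complete and power-sum symmetric functions. Let $c(\lambda)$ be the sum of contents and $z_\mu$ the centralizer order. The Frobenius character formula and the exponential formula give
$$\mathcal Z:=\sum_\lambda \mathsf s_\lambda\,\frac{\dim\lambda}{|\lambda|!}\,t^{|\lambda|}q^{c(\lambda)}=\exp\sum_{\mu\neq\emptyset}t^{|\mu|}H_\mu\frac{\mathsf p_\mu}{z_\mu}.$$
Set $e_m=t^m/m!$, with $e_m=0$ for $m<0$, and
$$\mathsf A_{ij}=\sum_{k\ge0}\mathsf h_k\,q^{\binom k2+k(1-i)}e_{k+j-i}\qquad(1\le i\le d,\ 0\le j\le d).$$
Let $\mathsf A$ be the square matrix formed by columns $1,\dots,d$. If $\lambda$ has at most $d$ rows and $l_m=\lambda_m-m$, then
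$$\mathsf s_\lambda=\det(\mathsf h_{l_m+i}),\qquad \frac{\dim\lambda}{|\lambda|!}t^{|\lambda|}=\det(e_{l_m+j}),\qquad c(\lambda)=\sum_{m=1}^d\Big[\tbinom{l_m+1}2-\tbinom{1-m}2\Big].$$
By Cauchy–Binet, $\det\mathsf A\equiv\mathcal Z \pmod{t^{d+1}}$. Since $\partial_t\mathsf A_{ij}=\mathsf A_{i,j-1}$, Cramer's rule gives $\partial_t\log\det\mathsf A=(\mathsf A^{-1}\mathsf A_{\bullet0})_1$.

Multiply all columns on the left by the inverse of $(e_{j-i})_{1\le i,j\le d}$, which is obtained by replacing $t$ by $-t$. The entries become $\delta_{ij}+\sum_{k\ge1}\mathsf h_k\mathsf K^{k}_{ij}$. Put $\nu=k+j-i$. Then $\mathsf K^k_{ij}=0$ if $\nu<0$. If $\nu\ge0$ and $k+j\le d$, the binomial theorem gives
$$\mathsf K^k_{ij}=q^{-\binom k2-kj}\,\frac{(t(q^k-1))^\nu}{\nu!}.$$
Expand the inverse matrix as a geometric series and take symmetric functions of degree $d$:
$$d\,t^{d-1}\sum_{\mu\vdash d}H_\mu\frac{\mathsf p_\mu}{z_\mu}=\sum_{\ell}(-1)^{\ell-1}\sum_{\substack{k_1+\dots+k_\ell=d\\k_\alpha\ge1}}\mathsf h_{k_1}\cdots\mathsf h_{k_\ell}\sum_{j_1,\dots,j_{\ell-1}\ge1}\ \prod_{\alpha=1}^\ell\mathsf K^{k_\alpha}_{j_\alpha j_{\alpha-1}},$$
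where $j_0=0$ and $j_\ell=1$.

Put $d_\alpha=k_1+\dots+k_\alpha$ and $\nu_\alpha=k_\alpha+j_{\alpha-1}-j_\alpha$. In a nonzero term all $\nu_\alpha\ge0$ and $j_\alpha=d_\alpha-(\nu_1+\dots+\nu_\alpha)$. In particular $k_\alpha+j_{\alpha-1}\le d$, and the product equals
$$t^{d-1}q^{-\binom d2}\prod_\alpha\frac{(q^{d-d_{\alpha-1}}-q^{d-d_\alpha})^{\nu_\alpha}}{\nu_\alpha!}.$$
The constraints are $\sum\nu_\alpha=d-1$ and $\nu_1+\dots+\nu_\alpha<d_\alpha$. Reversing the order of the indices turns them into the constraints defining $A$.

Finally take the Hall product with $\mathsf p_\mu$. The number $\langle\mathsf h_{k_1}\cdots\mathsf h_{k_\ell},\mathsf p_\mu\rangle$ counts the chains with $\mu_{S_\alpha}=d_\alpha$ for all $\alpha$. ∎

Let $\mathrm{Dir}_\mu$ be the Dirichlet law on the standard simplex, with density $(d-1)!\prod_i p_i^{\mu_i-1}/(\mu_i-1)!$.

**Proposition 2.3.** *For $s>0$,*
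$$H_\mu(s/d)=\frac{(2\sinh\frac s2)^{d-1}}{d!}\ \mathrm{Dir}_\mu\big(\Pi_s(\mu)\big).$$

*Proof.* Let $U_1<\dots<U_{d-1}$ be the order statistics of $d-1$ independent uniform points of $[0,1]$. By the multinomial law,
$$\frac{A(d_1,\dots,d_\ell)}{(q^d-1)^{d-1}}=\mathbb P\Big(U_{d_\alpha}<\frac{q^{d_\alpha}-1}{q^d-1}\ \text{ for }0<\alpha<\ell\Big).$$
If $p$ has law $\mathrm{Dir}_\mu$, then along any chain $(p_{S_\alpha})_\alpha$ has the same law as $(U_{\mu_{S_\alpha}})_\alpha$. The function $\varphi(S)=p_S-(q^{\mu_S}-1)/(q^d-1)$ is submodular, because a convex function of $\mu_S$ is supermodular. Take expectations in Lemma 2.1 and use Lemma 2.2 with $q^d=e^s$. ∎

We also need a second kind of positivity. Positivity of the polynomials $\Phi_\mu$ below was observed empirically in [DLM]. The idea of relating them to transportation polytopes comes from Douvropoulos [Do].

**Proposition 2.4.** *For $d\ge2$, the function $\Phi_\mu(q)=d!\,q^{\binom d2}H_\mu(u)/(q-1)^{d+n-2}$ is the $h$-polynomial of a simple polytope. Consequently there is a compactly supported, symmetric, positive measure $\nu_\mu$ on $\mathbb R$ such that*
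$$s^{-(d+n-2)}H_\mu(s/d)=\int e^{s\xi}\,d\nu_\mu(\xi).\tag{5}$$

*Proof.* Divide the columns of a $(d-1)\times d$ array into blocks of sizes $\mu_1,\dots,\mu_n$. Consider sets $B$ of cells that meet every row, and give $B$ the weight $(q-1)^{|B|}$. Let $n_B(S)$ count the rows whose cells in $B$ all lie in the blocks indexed by $S$. Then $A(\mu_{S_1},\dots,\mu_{S_\ell})$ is the total weight of the sets $B$ with $n_B(S_\alpha)\ge\mu_{S_\alpha}$ for all $\alpha<\ell$.

The function $\varphi_B(S)=(d-1)\mu_S-d\,n_B(S)$ is submodular and vanishes at $\emptyset$ and $[n]$. For every other $S$ it is nonzero, and it is negative exactly when $n_B(S)\ge\mu_S$. Lemmas 2.1 and 2.2 give
$$d!\,q^{\binom d2}H_\mu=\sum_{B:\ \varphi_B\ge0}(q-1)^{|B|}.$$

Let $T$ be the polytope of nonnegative arrays with row sums $d$ and block sums $(d-1)\mu_i$. By the supply–demand form of Hall's theorem, $\varphi_B\ge0$ if and only if some point of $T$ is supported inside $B$. The nontrivial inequalities are strict, so we may first reserve a small positive amount for each cell of $B$. Hence these sets $B$ are exactly the supports of points of $T$, and they index its nonempty faces.

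Such a $B$ is connected as a bipartite multigraph on rows and blocks, since the blocks of a component form a set with $\varphi_B=0$. So its face has dimension $|B|-(d+n-2)$. Every superset of a support is a support, so $T$ is simple. Thus $\Phi_\mu=\sum_{\text{faces}}(q-1)^{\dim}$ is its $h$-polynomial.

This polynomial has nonnegative coefficients and is palindromic of degree $\dim T=d(d-1)-(d+n-2)$. We have $d!\,H_\mu=(2\sinh\frac u2)^{d+n-2}q^{-\dim T/2}\Phi_\mu(q)$ and $2\sinh\frac u2=u\int_{-1/2}^{1/2}e^{u\xi}d\xi$. Formula (5) follows. ∎

## 3. Proof of Theorem A

We use standard facts about base polytopes [Fu]. Let $z$ be strictly supermodular with $z_\emptyset=0$. The polytope $\{y:y_{[n]}=z_{[n]},\ y_I\ge z_I\}$ has the face lattice of the permutohedron, and its vertices are linear in $z$. Its facet $y_I=z_I$ is the product of the polytopes of $S\mapsto z_S$ on $I$ and $S\mapsto z_{I\cup S}-z_I$ on $[n]\setminus I$.

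For integer $x$, formula (4) is Proposition 2.3 combined with (2). For general $x$, put $s=uX$ and $p_i=(x_i+uy_i)/X$. Then (4) becomes
$$\sum_gu^{2g}\mathcal F_g(x)=\frac1{X\prod_i x_i}\Big(\frac{\sinh(uX/2)}{uX/2}\Big)^{X-1}\int_{y_{[n]}=0,\ y_I\ge z_I}\prod_i\Big(1+\frac{uy_i}{x_i}\Big)^{x_i-1}dy,\tag{6}$$
where
$$z_I=\frac1u\Big(X\frac{e^{ux_I}-1}{e^{uX}-1}-x_I\Big)=-\tfrac12x_I(X-x_I)+O(u).$$
This $z$ is strictly supermodular, being a strictly convex function of $x_I$. Its coefficient of $u^j$ is a homogeneous polynomial in $x$ of degree $j+2$.

Subdivide the polytope barycentrically and pull each simplex back to the standard one. The vertices are linear in $z$ and the Jacobians are polynomial in $z$. Hence the right side of (6) extends holomorphically to a neighbourhood of $u=0$, and its Taylor coefficients are rational functions of $x$. They agree with those of the left side at all positive integer points, hence everywhere. This proves (4).

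Now replace $(x,y,u)$ in (6) by $(Rx,R^2y,R^{-3/2}v)$, divide by $R^{n-3}$, and let $R\to\infty$. The coefficient of $v^{2g}$ on the left tends to $F_g(x)$. Since $\sum y_i=0$, the right side tends to
$$\frac1{X\prod_i x_i}\int_{Z(x)}e^{v^2\phi_x(y)}dy,\qquad \phi_x(y)=\frac{X^3}{24}-\sum_i\frac{y_i^2}{2x_i}.$$
In the parametrization by simplices, the convergence is locally uniform for complex $v$. Comparing coefficients gives (3). ∎

**Corollary 3.1.** *The recursion (1) holds. Moreover, for $n\ge2$ the function $(x_1\cdots x_nF_g(x))^{1/(g+n-1)}$ is concave on the open simplex $X=1$.*

*Proof.* Let $T_g(x)=\int_{Z(x)}\phi_x^g/g!=X\,x_1\cdots x_n\,F_g(x)$. On the hyperplane $y_{[n]}=0$,
$$\operatorname{div}\Big(y\,\frac{\phi_x^g}{g!}\Big)=(2g+n-1)\frac{\phi_x^g}{g!}-\frac{X^3}{12}\frac{\phi_x^{g-1}}{(g-1)!}.$$
For $I\sqcup J=[n]$, the facet $y_I=-\frac12x_Ix_J$ is parametrized by $(y',y'')\in Z(x|_I)\times Z(x|_J)$ through $y_i=y'_i-\frac12x_ix_J$ and $y_j=y''_j+\frac12x_jx_I$. On it, $\phi_x(y)=\phi_{x|_I}(y')+\phi_{x|_J}(y'')$. The flux through this facet is therefore $\frac12x_Ix_J\sum_{g_1+g_2=g}T_{g_1}(x|_I)T_{g_2}(x|_J)$. Summing over facets gives (1).

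Iterating this splitting shows that $\phi_x=\sum_i x_i^3/24$ at every vertex, so $\phi_x>0$ on $Z(x)$. The set
$$\{(x,y,t):\ X=1,\ y\in Z(x),\ t\in\mathbb R^g_{\ge0},\ t_1+\dots+t_g\le\phi_x(y)\}$$
is convex, because $x_I(1-x_I)$ is concave and $y_i^2/x_i$ is jointly convex. Its fibre over $x$ has volume $T_g(x)$. The Brunn–Minkowski inequality gives the concavity. ∎

## 4. Three probabilistic lemmas

Fix $s>0$. For $0\le\theta\le1$ put
$$w(\theta)=ae^{s\theta},\qquad\beta(\theta)=s\theta+a-w(\theta),\qquad k=\tfrac s2\coth\tfrac s2-1.$$
The function $w$ increases from $a<1$ to $b>1$. The function $\beta$ is concave, vanishes at $0$ and $1$, and has $\beta'=s(1-w)$. So $0\le\beta\le s^2\min(\theta,1-\theta)$. Let $W=w(U)$ with $U$ uniform on $[0,1]$. Then $\mathbb EW=1$ and $\operatorname{Var}W=\int_0^1\beta=k$.

Let $x\ge1$. Substituting $t=xw(\theta)$, and using $ae^{-a}=be^{-b}$ and $\log(b/a)=s$, we find
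$$P_x=\frac{s(ax)^xe^{-ax}}{\Gamma(x)}\int_0^1e^{x\beta}d\theta,\qquad\partial_sP_x=\frac{(ax)^xe^{-ax}}{\Gamma(x)}.$$
Hence $f_x=\rho_xe^{x\beta}$ is a probability density on $[0,1]$, equal to $\rho_x$ at both endpoints. Under $f_x$, the variable $xw(\theta)$ is a $\mathrm{Gamma}(x)$ variable conditioned to lie in $[ax,bx]$. Since $D\log a=1-b$ and $(1-a)(b-1)=k+Dk$, logarithmic differentiation gives
$$D\rho_x=\rho_x\big(1-\rho_x-x(k+Dk)\big).\tag{7}$$

**Lemma 4.1.**

(a) *We have $\rho_x\le e^{-xk}$, and $\rho_x(e^{\alpha xk}-1)\le\alpha(1-\rho_x)$ for $0\le\alpha\le1$. In particular $xk\rho_x\le1-\rho_x$.*

(b) *For $\lambda<1$, let $f$ be the probability density proportional to $f_xe^{\lambda xw}$. Under $f$, the mean of $w$ is $1+\lambda(1-\hat\rho)/(1-\lambda)$ for some $\hat\rho$ between $f(0)$ and $f(1)$. Under $f_x$, the mean of $w$ is $1$ and its variance is $(1-\rho_x)/x$.*

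(c) *The function $V_x(c)=\int_0^1(c-w)_+(1-f_x)\,d\theta$ is nonnegative. If $0<\eta\le k/(2s^2)$, the interval $[w(\eta),w(1-\eta)]$ contains $1$, and on it $V_x\ge\frac14as\eta^2(1-\rho_x)$.*

*Proof.* (a) The first bound is Jensen's inequality. It gives $e^{\alpha xk}-1\le\rho_x^{-\alpha}-1\le\alpha(\rho_x^{-1}-1)$.

(b) Integrate $f'=xs(1-(1-\lambda)w)f$ over $[0,1]$. Since $f(1)/f(0)=e^{\lambda xs}$, the mean value theorem gives $f(1)-f(0)=\lambda xs\hat\rho$. This proves the formula for the mean. Differentiating at $\lambda=0$ gives the variance.

(c) Both $V_x$ and $V_x'$ vanish at $a$ and $b$, because the two laws have equal mass and equal mean. The second derivative has the sign of $1-f_x$, which follows the pattern $+,-,+$. So $V_x$ first increases and then decreases on $[a,b]$.

By (a), $1-f_x\ge\frac12(1-\rho_x)$ within distance $\eta$ of either endpoint. In particular the maximum of $f_x$, where $w=1$, lies outside these two intervals. Since $w'\ge as$, both
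$$V_x(w(\eta))=\int_0^\eta(w(\eta)-w)(1-f_x)\,d\theta,\qquad V_x(w(1-\eta))=\int_{1-\eta}^1(w-w(1-\eta))(1-f_x)\,d\theta$$
are at least $\frac14as\eta^2(1-\rho_x)$. ∎

The next lemma is a second-order version of the cycle lemma behind Takács's ballot theorem [Ta]. The convex minorant argument is inspired by work on sticky particles; compare [Vy].

**Lemma 4.2.** *Let $\omega$ be a $1$-periodic positive measure on $\mathbb R$ consisting of finitely many atoms per period, with mass $m$ per period. Call a non-atom $\theta_0$ good if, for all real $c$,*
$$\int_{\theta_0}^{\theta_0+1}(c-e^{s\theta})_+\,(d\theta-d\omega)\ge0\qquad\text{and}\qquad\int_{\theta_0}^{\theta_0+1}(e^{s\theta}-c)_+\,(d\theta-d\omega)\ge0 .$$
*Then the good points have Lebesgue measure $(1-m)_+$ per period.*

*Proof.* Decreasing $\omega$ enlarges the good set, so it suffices to treat $m<1$. Choose a function $\Psi$ on $(0,\infty)$ whose second derivative is the image of $d\theta-d\omega$ under $\theta\mapsto e^{s\theta}$. Then $\Psi'(e^sz)=\Psi'(z)+1-m$, so $\Psi(e^sz)-e^s\Psi(z)$ is affine in $z$.

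Put $z_0=e^{s\theta_0}$. For $c\in[z_0,e^sz_0]$, the two inequalities say that the tangents to $\Psi$ at $z_0$ and at $e^sz_0$ lie below $\Psi$ on this interval. The inequalities for other $c$ follow from these, since $m<1$.

By the scaling relation, $\theta_0$ is therefore good exactly when, for every $j\in\mathbb Z$, the tangent at $e^{js}z_0$ lies below $\Psi$ on $[e^{(j-1)s}z_0,e^{(j+1)s}z_0]$. The slopes of these tangents increase with $j$. Comparing successive tangents shows that $\theta_0$ is good exactly when the tangent at $z_0$ lies below $\Psi$ everywhere.

Let $\zeta(\theta)=\Psi'(e^{s\theta})$. It has slope $1$ between atoms, jumps down at atoms, and satisfies $\zeta(\theta+1)=\zeta(\theta)+1-m$. For every real $l$, the function $\Psi(z)-lz$ attains its minimum, and cannot do so at an atom. Thus $\zeta$ maps the good set monotonically onto $\mathbb R$, and it is injective there outside a countable set. Being piecewise a translation, it preserves Lebesgue measure on the good set. One period of good points therefore has measure $1-m$. ∎

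**Lemma 4.3.** *Let $\theta_i\in[0,\infty]$ be independent, with densities at most $\alpha_i\le1$ on $[0,\eta]$, where $\eta\le1$. For weights $m_i\ge0$ and $l>0$,*
$$\mathbb P\Big(\exists\,\vartheta\le\eta:\ \sum_im_i\mathbf 1[\theta_i\le\vartheta]>l\vartheta\Big)\le\frac1l\sum_im_i\alpha_i .$$

*Proof.* By monotone coupling we may take $\theta_i$ uniform on $[0,1/\alpha_i]$. Then $\vartheta^{-1}\sum_i m_i\mathbf 1[\theta_i\le\vartheta]$ is a nonnegative martingale as $\vartheta$ decreases from $\eta$. Apply Doob's inequality. ∎

## 5. The Dirichlet measure of the permutohedron

**Proposition 5.1.** *Along any sequence of pairs $(\mu,s)$ with $N:=d\,s^2\varepsilon(s)\to\infty$,*
$$\mathrm{Dir}_\mu(\Pi_s(\mu))\sim\sqrt{\varepsilon(s)}\ \prod_iP_{\mu_i}(s).$$

It suffices to argue along subsequences. If $d$ is bounded, then $s\to\infty$, the polytope exhausts the simplex, and both sides tend to $1$. So assume $d\to\infty$, and that either $s\to\infty$ or $s$ is bounded. In both cases $d\varepsilon\to\infty$; in the first, $\varepsilon\to1$ by Lemma 4.1(a).

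### 5.1 Reduction

Put $m_i=\mu_i/d$ and $\rho_i=\rho_{\mu_i}$. Under $\mathbb P$, let the $\theta_i$ be independent with densities $f_{\mu_i}$, and put $w_i=w(\theta_i)$. By Lemma 4.1(b), the variable $\Sigma=\sum_im_iw_i-1$ has mean $0$ and standard deviation
$$\sigma=\sqrt{\varepsilon/d}=s\varepsilon/\sqrt N .$$
Define
$$\Delta_-(c)=\mathbb E(c-W)_+-\sum_im_i(c-w_i)_+,\qquad\Delta_+(c)=\mathbb E(W-c)_+-\sum_im_i(w_i-c)_+ .$$
Then $\Delta_--\Delta_+=\Sigma$. Let $Q$ be the event
$$\Delta_-(c)\ge0\ \text{ for }c\le1,\qquad\Delta_+(c)\ge0\ \text{ for }c\ge1,\qquad|\Sigma|\le N^{1/4}\sigma .$$
In the coordinates $(w_i)$, these conditions define a convex subset of $[a,b]^n$.

With $p_i=m_iw_i$ we have
$$\sum_i m_i(c-w_i)_+=\max_I(cm_I-p_I),\qquad\mathbb E(c-W)_+=\max_{0\le m\le1}\Big(cm-\frac{e^{sm}-1}{e^s-1}\Big).$$
By Legendre duality, the slice $Q\cap\{\Sigma=0\}$ is exactly $\Pi_s(\mu)$.

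The Dirichlet law is the law of $(\Gamma_i/d)_i$ for independent $\mathrm{Gamma}(\mu_i)$ variables conditioned on $\sum_i\Gamma_i=d$. The density of $\sum_i\Gamma_i/d$ at $1$ is $d^de^{-d}/(d-1)!\sim\sqrt{d/2\pi}$. Hence
$$\mathrm{Dir}_\mu(\Pi_s(\mu))\sim\sqrt{\frac{2\pi}d}\ \prod_iP_{\mu_i}\cdot\mathbb P(Q)\,\frac{\varrho(0)}\sigma ,$$
where $\varrho$ is the density of $\Sigma/\sigma$ given $Q$, defined by integration over slices.

The joint density of the $w_i$ is log-concave, since $\mu_i\ge1$. So $\varrho$ is log-concave by Prékopa's theorem. Log-concave densities that converge weakly to the Gaussian also converge pointwise [CS, Proposition 2]. It therefore suffices to prove
$$\mathbb P(Q)\sim\varepsilon,\qquad\text{and}\qquad\Sigma/\sigma\Rightarrow\mathcal N(0,1)\ \text{ given }Q.\tag{8}$$

For real $t$, let $\mathbb P^t$ be the probability measure proportional to $e^{t\Sigma/\sigma}\mathbb P$. Under it the $\theta_i$ are still independent, with densities $f_i^t\propto f_{\mu_i}e^{\lambda\mu_iw}$, where $\lambda=t/\sqrt{d\varepsilon}\to0$. In each case below we check that
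$$1-f^t_i(0)\sim1-\rho_i\sim1-f^t_i(1),\quad\text{uniformly in $i$ and in bounded }t.\tag{9}$$
Lemma 4.1(b) then gives $\mathbb E^t[\Sigma/\sigma]\to t$ locally uniformly. Integrating in $t$, we obtain
$$\mathbb E\,e^{t\Sigma/\sigma}\to e^{t^2/2}.\tag{10}$$

### 5.2 The case $s\to\infty$

The density $f_x$ is proportional to $(we^{-w})^x$. On the set where $1/e\le w\le1$, which has length $1/s$, we have $we^{-w}\ge e^{-2}$. Also $\mathbb Ee^{\lambda\mu_i(w_i-1)}\ge1$ by Jensen's inequality. So for $|\lambda|\le\frac12$,
$$f_i^t\le s\,(e^3we^{-w/2})^{\mu_i}.$$
This tends to $0$ uniformly for $\theta\in[0,\frac34]\cup[1-\frac3s,1]$, where $w\le be^{-s/4}$ or $w\ge e^{-3}s$. In particular (9) holds.

Apply Lemma 4.3 with $l=1$ at each endpoint, and integrate the resulting bounds on distribution functions. With probability tending to $1$, we get $\Delta_-(c)\ge0$ for $c\le w(\frac34)$ and $\Delta_+(c)\ge0$ for $c\ge e^{-3}b$.

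The sums $\sum_i m_i(1-w_i)_+$ and $\sum_i m_i(w_i-1)_+$ have mean at most $\frac12$, because $\mathbb Ew_i=1$ and $\operatorname{Var}w_i\le1$. Their variances are at most $\sigma^2\to0$. So both are at most $\frac23$ with probability tending to $1$. On this event the remaining values of $c$ are covered as follows.

- If $w(\frac34)\le c\le1$, then $\sum_i m_i(c-w_i)_+\le\frac23c$, while $\mathbb E(c-W)_+\ge(\frac34-\frac1s)c$.
- If $1\le c\le e^{-3}b$, then $\sum_i m_i(w_i-c)_+\le\frac23$, while $\mathbb E(W-c)_+\ge\frac bs(1-4e^{-3})>\frac23$.

Chebyshev's inequality handles the condition on $\Sigma$. Thus $\mathbb P(Q)\to1$, and (8) follows from (10).

### 5.3 The case of bounded $s$

Here $\varepsilon$ may tend to $0$, so all errors must be small relative to $\varepsilon$. Fix a constant $C_0$ with $s^2\le C_0k$, and note that $a$ is bounded below.

We have $|\log(f_i^t/f_{\mu_i})|\le|\lambda|\mu_is=|t|\mu_is^2/\sqrt N$. So for $0\le\eta\le1/(4C_0)$ and large $N$, Lemma 4.1(a) gives
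$$|f^t_i(\theta)-\rho_i|\le C_0\big(\eta+|t|/\sqrt N\big)(1-\rho_i)\qquad\text{if }\min(\theta,1-\theta)\le\eta.\tag{11}$$
Taking $\eta=0$ proves (9). Lemma 4.1(a) also gives
$$\sum_im_i^2\rho_i\le\frac\varepsilon{dk}\le\frac{C_0\varepsilon^2}N.\tag{12}$$

We shall prove that $\mathbb P^t(Q)\sim\varepsilon$ for every fixed $t$. This implies (8), because then
$$\mathbb E[e^{t\Sigma/\sigma}\mid Q]=\mathbb E[e^{t\Sigma/\sigma}]\ \frac{\mathbb P^t(Q)}{\mathbb P(Q)}\to e^{t^2/2}.$$

**Splitting off uniform points.** The density $f^t_i$ is log-concave, so its minimum $\rho_i^*$ is attained at an endpoint. Also $\rho_i^*\le\rho_i$, since the ratio $f_i^t/f_{\mu_i}$ is monotone and hence at most $1$ at one endpoint.

Sample $\mathbb P^t$ as follows. Put each $i$ independently into a set $R$ with probability $\rho^*_i$. If $i\in R$, take $\theta_i$ uniform on $[0,1]$. Otherwise give it the density $(f^t_i-\rho_i^*)/(1-\rho_i^*)$. By (9) and (12), $(1-m_R)/\varepsilon\to1$ in $L^2$.

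For fixed $|\delta|<\frac12$, let $B_\delta$ be the event that for all $c$,
$$\sum_{i\in R}m_i(c-w_i)_+\le(1-\delta\varepsilon)\mathbb E(c-W)_+,\qquad\sum_{i\in R}m_i(w_i-c)_+\le(1-\delta\varepsilon)\mathbb E(W-c)_+ .$$
A *rotation* adds the same number modulo $1$ to all $\theta_i$ with $i\in R$, and leaves the other points fixed. Rotations preserve $\mathbb P^t$. Average over rotations and apply Lemma 4.2 to the masses $m_i/(1-\delta\varepsilon)$, $i\in R$. For every rotation-invariant event $A$ this gives
$$\mathbb P^t(B_\delta\cap A)=\mathbb E^t\Big[\frac{(1-m_R-\delta\varepsilon)_+}{1-\delta\varepsilon}\mathbf 1_A\Big]=\varepsilon\Big(\frac{1-\delta}{1-\delta\varepsilon}\,\mathbb P^t(A)+o(1)\Big).\tag{13}$$

**Upper bound.** On $Q$ we have $\Delta_\pm\ge-|\Sigma|\ge-s\varepsilon N^{-1/4}$ everywhere. Moreover $\Delta_-(c)$ can be negative only for $c\ge1$, where
$$\mathbb E(c-W)_+\ge\tfrac12\mathbb E|W-1|\ge\frac k{2s}\ge\frac s{2C_0}.$$
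The symmetric statement holds for $\Delta_+$. Dropping the terms with $i\notin R$, we see that $Q\subset B_{-\delta}$ for every fixed $\delta>0$ and large $N$. By (13), $\limsup\mathbb P^t(Q)/\varepsilon\le1$.

**Lower bound.** Fix $0<\delta<\frac12$ and $0<\eta\le1/(4C_0)$. Define two rotation-invariant events.

- $A_1$: for each endpoint of $[0,1]$ and every $\vartheta\le\eta$, the points with $i\notin R$ within distance $\vartheta$ of that endpoint have total weight $\sum m_i$ at most $\delta\varepsilon\vartheta$.
- $A_2$: after every rotation, $\Delta_\pm\ge0$ on $[w(\eta),w(1-\eta)]$ and $|\Sigma|\le N^{1/4}\sigma$.

On $A_1$ we have $\sum_{i\notin R}m_i(c-w_i)_+\le\delta\varepsilon\,\mathbb E(c-W)_+$ for $c\le w(\eta)$, and similarly at the other end. Hence $B_\delta\cap A_1\cap A_2\subset Q$.

By (11), for large $N$ we have $f^t_i-\rho^*_i\le2C_0\eta(1-\rho_i)$ within distance $\eta$ of the endpoints. Apply Lemma 4.3, with the points of $R$ moved to $\infty$. It gives $\mathbb P^t(A_1)\ge1-4C_0\eta/\delta$.

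We next show that $\mathbb P^t(A_2)\to1$. First work under $\mathbb P$. By Lemma 4.1(c),
$$\mathbb E\Delta_\pm(c)=\sum_im_iV_{\mu_i}(c)\ge\tfrac14a\eta^2s\varepsilon\qquad\text{on }[w(\eta),w(1-\eta)].$$
Put $Y(c)=\sum_im_i(\mathbf 1[w_i\le c]-\mathbb P(w_i\le c))$. Then $\sup_c|\Delta_\pm-\mathbb E\Delta_\pm|\le\int_a^b|Y|$. If $w_i'$ is an independent copy of $w_i$, Cauchy–Schwarz gives
$$\mathbb E\Big(\int_a^b|Y|\Big)^2\le\frac s2\sum_im_i^2\,\mathbb E|w_i-w_i'|\le s\sum_im_i^2\sqrt{\operatorname{Var}w_i}\le s\,\sigma\,\|m\|_2 .$$
Writing $m_i=m_i\rho_i+m_i(1-\rho_i)$ and using (12), we get $\|m\|_2\le2\varepsilon$ for large $N$. So the last bound is at most $2s^2\varepsilon^2/\sqrt N$. Therefore, with probability tending to $1$,
$$\Delta_\pm\ge\tfrac18a\eta^2s\varepsilon\ \text{ on }[w(\eta),w(1-\eta)],\qquad|\Sigma|\le\tfrac12N^{1/4}\sigma.\tag{14}$$
The same holds under $\mathbb P^t$, since $d\mathbb P^t/d\mathbb P$ is bounded in $L^2$ by (10).

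Now let
$$\Omega=\sup_{\mathcal I}\Big|\sum_{i\in R}m_i\big(\mathbf 1[\theta_i\in\mathcal I]-|\mathcal I|\big)\Big|,$$
where $\mathcal I$ ranges over the arcs of $\mathbb R/\mathbb Z$. This quantity is rotation-invariant. By integration by parts, a rotation changes $\Delta_\pm$ and $\Sigma$ by at most $2s\Omega$.

Given $R$, the process $(1-\vartheta)^{-1}\sum_{i\in R}m_i(\mathbf 1[\theta_i\le\vartheta]-\vartheta)$ is a martingale. Doob's inequality on $[0,\frac12]$, symmetry and (12) give $\mathbb E^t\Omega^2=O(\varepsilon^2/N)$. So $s\Omega=O(\sigma)$ in probability, which is negligible compared with both margins in (14). Hence $\mathbb P^t(A_2)\to1$.

By (13),
$$\liminf\mathbb P^t(Q)/\varepsilon\ge(1-\delta)(1-4C_0\eta/\delta).$$
Let $\eta\to0$ and then $\delta\to0$. This completes the proof of Proposition 5.1. ∎

## 6. Extracting the genus

In this section $C$ and the constants implied by $\asymp$ are absolute. Put
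$$\gamma_x=xk-(1-\rho_x),\qquad G=DL-(d+n-2)=1-k+\sum_i\gamma_{\mu_i}.$$
The equation $DL=r$ reads $G=2g$. We have $G\to1$ as $s\to0$. Since $n\le d$, we also have $G\ge(d-1)(k-1)$. So a solution exists when $d\ge2$ and $g\ge1$.

**Lemma 6.1.** *If $d\ge2$ and $G(s)\ge1$, then*
$$|DG|+|D^2G|\le CG,\qquad G\le1+C\,d\,s^2\varepsilon,\qquad|D\varepsilon|\le C\varepsilon .$$

*Proof.* We have $k\asymp\min(s,s^2)$ and $|D^jk|\le Ck$ for $j\le3$. By (7) and Lemma 4.1(a), $|D\rho_x|\le C(1-\rho_x)$. This proves the third bound. We claim that for all $x\ge1$ and $s>0$,
$$\gamma_x\asymp xk(1-\rho_x),\qquad|D\gamma_x|+|D^2\gamma_x|\le C\gamma_x.\tag{15}$$

If $xk\ge2$, then $\gamma_x\asymp xk$ and $1-\rho_x\asymp1$. By (7) and $\rho_x\le e^{-xk}$, both $D\rho_x$ and $D^2\rho_x$ are bounded. This gives (15).

If $xk\le2$, then $s$ and $y=xs^2$ are bounded, and $xk\asymp y\asymp1-\rho_x$. By Lemma 4.1(b),
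$$\gamma_x=x\int_0^1(w-1)^2(1-f_x)\,d\theta=2x\int_a^bV_x(c)\,dc .$$
The functions $(w-1)/s$ and $\beta/s^2$ are smooth in $(\theta,s)$, including at $s=0$. So $(1-f_x)/y$ is smooth in $(\theta,s,y)$, and the first integral expresses $\gamma_x$ as $y^2$ times a smooth function of $(s,y)$. In these variables $D=s\partial_s+2y\partial_y$, so $|D^j\gamma_x|\le Cy^2$ for $j\le2$. The second integral and Lemma 4.1(c) give $\gamma_x\ge y^2/C$. This proves (15).

Finally, $G\ge1$ and $G\ge(d-1)(k-1)$ give $k\le G+1$, hence $\sum_i\gamma_{\mu_i}\le2G$. The first two bounds follow by summing (15). ∎

**Proof of Theorem C.** Take any sequence $(g,\mu,s)$ with $g\to\infty$ and $G(s)=2g$. By Lemma 6.1 we may pass to a subsequence along which $DG(s)/(2g)$ has a limit $v$. The same lemma and Gronwall's inequality give $G\asymp g$ on $[s/2,2s]$. Hence $N\to\infty$ throughout this interval, and Proposition 5.1 applies there.

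Let $M(s)$ denote the function (5), and let $\Lambda=L-(d+n-2)\log s$, so that $D\Lambda=G$. By Propositions 2.3 and 5.1, $M\sim\sqrt\varepsilon\,e^\Lambda/d!$ on the interval.

Fix $t\in\mathbb R$ and put $s'=s(1+t/\sqrt{2g})$. Lemma 6.1 and Taylor's formula in $\log s$ give $\varepsilon(s')\sim\varepsilon(s)$ and
$$\Lambda(s')-\Lambda(s)=t\sqrt{2g}+\tfrac12(v-1)t^2+o(1).$$
Give $\xi$ the probability law $e^{s\xi}d\nu_\mu(\xi)/M(s)$, and put $T=(s\xi-2g)/\sqrt{2g}$. Then
$$\mathbb Ee^{tT}=e^{-t\sqrt{2g}}\,M(s')/M(s)\to e^{(v-1)t^2/2}.$$
Convexity in $t$ forces $v\ge1$, and $T\Rightarrow\mathcal N(0,v-1)$.

Take the coefficient of $s^{2g}$ in (5) and use the symmetry of $\nu_\mu$:
$$\frac{h_{g,\mu}}{r!\,d^r}=\frac2{(2g)!}\int_{\xi>0}\xi^{2g}d\nu_\mu=\frac{2M(s)}{s^{2g}}\cdot\frac{(2g/e)^{2g}}{(2g)!}\cdot\mathbb E\Big[\Big(1+\frac T{\sqrt{2g}}\Big)_+^{2g}e^{-T\sqrt{2g}}\Big].$$
The function inside the expectation is at most $1$ and tends locally uniformly to $e^{-T^2/2}$. So the expectation tends to $v^{-1/2}$. Stirling's formula and $2gv\sim D^2L(s)$ give the stated equivalent. Since the sequence was arbitrary, the convergence is uniform. ∎

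**Proof of Theorem B.** The function $K$ is strictly convex, since $\log J$ is a cumulant generating function, and $K'(0)=0$. So $\tau K'$ increases strictly from $0$ to $\infty$, and the solution $\tau$ is unique.

Fix $g$, $n$ and $x$. Let $d\to\infty$ with $\mu/d\to x$, and write $s=\sqrt{\tau/d}$. Locally uniformly in $\tau>0$, we have $\mu_i\beta\to\frac12\tau x_i\theta(1-\theta)$. Together with the central limit theorem for Gamma variables, this gives
$$\rho_{\mu_i}\to\frac{e^{-\tau x_i/8}}{J(\tau x_i)},\qquad P_{\mu_i}\to\sqrt{\frac{\tau x_i}{2\pi}}\,J(\tau x_i).$$
Using (7) for the derivative, we obtain
$$\varepsilon\to\varepsilon_0,\qquad G\to1+2\tau K',\qquad D^2L\to4(\tau\partial_\tau)^2K,\qquad e^{L}\sim s^{d-1}\tau^{n/2}e^{K}\prod_i\sqrt{\frac{x_i}{2\pi}}.$$
By the intermediate value theorem, there are solutions of $G(s)=2g$ for which $d\,s^2$ tends to the solution $\tau$ of $\tau K'=g-\frac12$. Along them, the main term of Theorem C is equivalent to
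$$e^dd^{\,3g-3+3n/2}\prod_i\sqrt{\frac{x_i}{2\pi}}\ \cdot\ \frac{e^{K}}{2\pi\tau^{g-1/2}}\sqrt{\frac{\varepsilon_0}{(\tau\partial_\tau)^2K}} .$$
By (2) and Stirling's formula,
$$\frac{h_{g,\mu}}{r!}\sim e^dd^{\,3g-3+3n/2}\prod_i\sqrt{\frac{x_i}{2\pi}}\ \cdot\ F_g(x).$$
So the relative error in Theorem B at $(g,x)$ is a limit of relative errors in Theorem C in the same genus. The latter tend to $0$ uniformly in $\mu$ as $g\to\infty$. ∎
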